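\documentclass[letterpaper,10pt,oneside]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ep}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\def\qed{\hfill ~\vrule height6pt width6pt depth0pt\vspace{3mm}}
\newcommand{\kk}{\Bbbk}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\Spec}{Spec}
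\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Algebraicity of Higher Lie Algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a germ of analytic or formal Lie algebroid whose anchor is surjective outside a set of codimension three is isomorphic to one with algebraic structure functions. The isotropy is arbitrary and the singular set need not be a point. Lie $n$-algebroids which reduce to a transitive Lie algebroid off their singular set, such as generically transitive Courant algebroids, are algebraic up to weak equivalence from codimension $n+2$ on. This bound is optimal for every $n$. As an application, the vector fields vanishing on an analytic subspace of codimension at least three come from a Lie algebroid if and only if the subspace is algebraic in suitable coordinates.
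\end{abstract}
\tableofcontents

\section{Introduction}

This paper concerns the structure of Lie algebroids and Lie $n$-algebroids near their singular points. Split Lie $n$-algebroids were put forward by Sheng and Zhu \cite{SZ} in order to handle NQ manifolds by means of vector bundles and brackets. They classified the 2-term abelian extensions of a Lie algebroid, and showed that the Lie 2-algebroid of an exact Courant algebroid is the trivial extension of $TM$ by the acyclic complex $T^*M\to T^*M$. This gave them an explicit model, which they integrated.

No such model is available where the rank of the anchor drops. The structure functions there solve the nonlinear differential equation $Q^2=0$, whose solutions depend in general on arbitrary functions. The linearization and Levi theorems \cite{Conn,Zung} remove these functions only to the extent that the isotropy is semisimple. We show that they disappear altogether when the singular set is small. A convergent or formal power series is called algebraic if it satisfies a nonzero polynomial equation over the field of rational functions. Our first result (Theorem \ref{thm:one}) is the following.
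\begin{quote}\em
A germ of analytic or formal Lie algebroid which is transitive outside a set of codimension at least $3$ has algebraic structure functions in a suitable system of coordinates and a suitable frame.
\end{quote}
In the analytic case the coordinates and the frame are analytic. In the formal case the statement includes convergence, and it applies to Taylor series of smooth Lie algebroids.

Call a Lie $n$-algebroid strongly transitive on an open set if, over that set, it resolves a transitive Lie algebroid. For Lie algebroids and Courant algebroids this just says that the anchor is onto. The higher version (Theorems \ref{thm:main} and \ref{thm:sharp}) reads as follows.
\begin{quote}\em
A Lie $n$-algebroid which is strongly transitive outside a set of codimension at least $n+2$ is weakly equivalent to an algebraic one. For every $n$, this fails in codimension $n+1$.
\end{quote}
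Isolated singularities of analytic spaces are known to be algebraic \cite{Artin69,Elkik}, while Whitney \cite{Whitney} showed that non-isolated ones need not be. Our singular sets may have any dimension. It is the Jacobi identity that excludes examples like Whitney's.

This has a consequence for singular foliations. Androulidakis and Zambon \cite{AZ} asked whether every singular foliation is locally the image of the anchor of a Lie algebroid; see also \cite[Question 3.1.3]{LLR}. A basic test case is the foliation $I\cdot T$ of all vector fields with coefficients in an ideal $I$. Powers of the maximal ideal were treated recently in \cite{DHKQ}. We settle the question for all analytic ideals of height at least three (Theorem \ref{thm:ideal}):
\[
I\cdot T\ \text{ comes from a Lie algebroid}\quad\Longleftrightarrow\quad I\ \text{ is algebraic in suitable coordinates.}
\]
The left side may be read in the smooth, analytic or formal sense. Thus algebraic singularities are characterized among analytic ones by a property from Lie theory. In particular the general question has a negative answer.

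The proof works with extensions on the transitive locus $U$. In Section \ref{sec:rep} we build a faithful representation on $U$ as an iterated extension. In Section \ref{sec:ext} we use it to embed the given Lie algebroid $A$ in an exact sequence
\[
0\longrightarrow A\longrightarrow B\longrightarrow \cO^r\longrightarrow 0,
\]
where $B$ is described by the infinitesimal symmetries of a single tensor $s$. This replaces the differential equation $Q^2=0$ by polynomial equations for $s$. The vanishing of $H^1(U,A)$ says that $s$ is infinitesimally stable, and Artin approximation then makes $s$ algebraic. A Moser argument does the same for the map $B\to\cO^r$. Section \ref{sec:higher} contains the higher case and the applications.

We point out three limits. For a Courant algebroid we algebraize the underlying Lie 2-algebroid, not the symplectic form. For smooth Lie algebroids the conclusion concerns Taylor series only. Lie $n$-algebroids with higher isotropy at the generic point are not treated.

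\vspace{3mm}
\noindent{\bf Notations:} $\kk$ is $\R$ or $\C$. The ring $R$ is either $\kk[[x_1,\dots,x_d]]$ or the ring $\kk\{x_1,\dots,x_d\}$ of convergent series. Its maximal ideal is $\fm$ and its fraction field is $F$. The subring of algebraic series is $R^h$. The letter $S$ stands for $R$ or $R^h$, and $T=\bigoplus_\mu S\,\partial_\mu$. Codimension is measured in $\Spec S$, so for real analytic data it is the codimension of the complex zero set. A module and the associated sheaf are denoted by the same letter, and $E_F$ is the generic fibre of a sheaf $E$.

\section{Preliminaries}

\subsection{Lie $n$-algebroids over local rings}

A {\bf Lie--Rinehart algebra} over $S$ is a finitely generated $S$-module $A$ with a $\kk$-bilinear Lie bracket and an $S$-linear, bracket-preserving anchor $\rho:A\to T$ satisfying the Leibniz rule. It is a {\bf Lie algebroid} if $A$ is free.

Following \cite{SZ}, a {\bf Lie $n$-algebroid} $\cA$ over $S$ consists of free modules $A_0,\dots,A_{-n+1}$ of finite rank, an anchor $\rho:A_0\to T$, and a degree 1 derivation $Q$ of $\Sym_S(\cA[1]^*)$ with $Q^2=0$ and $Q(g)=\rho^*dg$ for $g\in S$. The linear part of $Q$ gives a complex
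\begin{equation}\label{eq:cx}
0\longrightarrow A_{-n+1}\xrightarrow{\ l_1\ }\cdots\xrightarrow{\ l_1\ }A_0\xrightarrow{\ \rho\ }T\longrightarrow0,
\end{equation}
and $H^0(\cA)=A_0/l_1(A_{-1})$ is a Lie--Rinehart algebra. A {\bf weak equivalence} is a morphism of NQ manifolds over $S$ whose linear part is a quasi-isomorphism.

\begin{defi}
$\cA$ is {\bf strongly transitive} on an open set $U\subset\Spec S$ if the restriction of \eqref{eq:cx} to $U$ is exact at every term other than $A_0$.
\end{defi}

\begin{ep}\label{ep:courant}{\rm
After the choice of a splitting, the NQ manifold of a Courant algebroid $E$ \cite{Roy} is a Lie 2-algebroid whose complex is $T^*\xrightarrow{\rho^*}E\xrightarrow{\rho}T$, up to sign. Where $\rho$ is onto, $\rho^*$ is injective. So this Lie 2-algebroid is strongly transitive exactly where $E$ is transitive.}
\end{ep}

The ring $R$ is faithfully flat over $R^h$, and $R^h$ is stable under the $\partial_\mu$. Any of the above structures over $R^h$ therefore extends to $R$ by the Leibniz rule.

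\begin{defi}
A Lie--Rinehart algebra, a Lie $n$-algebroid or an ideal over $R$ is {\bf algebraic} if, after a change of coordinates (an automorphism of the $\kk$-algebra $R$), it is obtained in this way from $R^h$, up to isomorphism.
\end{defi}

We use the following theorem of Laurent-Gengoux and Louis, which extends \cite{LLS}.

\begin{thm}[\cite{LL}]\label{thm:LL}
Every free resolution of a Lie--Rinehart algebra $A$ carries a Lie $\infty$-algebroid structure inducing the bracket and the anchor of $A$. Any two Lie $\infty$-algebroids resolving $A$ are related by a morphism inducing the identity of $A$.
\end{thm}

\subsection{Complements of small sets}

Let $Z\subset\Spec S$ be closed of codimension $c\ge3$, possibly empty, and let $U$ be its complement. Since $S$ is a regular henselian local ring, the following facts hold \cite{SGA2}.
\begin{itemize}
\item[(U1)] $\Gamma(U,\cO)=S$ and $H^i(U,\cO)=0$ for $1\le i\le c-2$. For $i\ge1$, each element of $H^i(U,\cO)$ is killed by a power of the ideal of $Z$.
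\item[(U2)] Line bundles on $U$ are trivial. The sections of a vector bundle on $U$ form a finitely generated module and generate the bundle.
\item[(U3)] If $\kk=\C$, finite \'etale covers of $U$ are trivial (purity).
\end{itemize}
We put $\Omega^p=\wedge^pT^*$, and write $H^\bullet_{\rm dR}(U)$ for the hypercohomology of $\Omega^\bullet$ on $U$.

\begin{lem}\label{lem:flat}
Let $S=R$.
\begin{itemize}
\item[\rm(i)] An element of $F$ killed by all $\partial_\mu$ lies in $\kk$.
\item[\rm(ii)] A coherent sheaf on $U$ which locally admits a connection is locally free.
\item[\rm(iii)] A vector bundle on $U$ with a flat connection has a global horizontal frame.
\item[\rm(iv)] $H^2_{\rm dR}(U)=0$.
\end{itemize}
\end{lem}
\pf A nonzero ideal of $R$ stable under all $\partial_\mu$ is the unit ideal, as one sees by differentiating an element of least order. The same follows for localizations of $R$. Applied to the ideal of denominators, this gives (i). Applied to Fitting ideals, which are stable in the presence of a connection, it gives (ii).

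In (iii), the module of sections is finitely generated and has a flat connection. It is free by the argument for (ii), and it has a horizontal basis by the Frobenius theorem.

For (iv), use the spectral sequence starting from $H^i(U,\Omega^p)$. The row $i=0$ is the de Rham complex of $R$, which is exact in positive degrees. The row $i=1$ is zero. It remains to consider a class in $H^2(U,\cO)$ killed by all $\partial_\mu$. Its annihilator is stable under the $\partial_\mu$, and is nonzero by (U1). So the class vanishes. \qed

\subsection{Artin approximation}

We need two theorems of Artin.
\begin{itemize}
\item[(A1)] A formal solution $y(x)$ of a system of polynomial equations over $\kk$ can be approximated to any order by solutions in $R^h$ \cite{Artin69}.
\item[(A2)] A formal solution $y(x)$, with $y(0)=0$, of a system of convergent equations $\Phi(x,y)=0$ can be approximated to any order by convergent solutions \cite{Artin68}.
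\end{itemize}
Neither applies to differential equations such as $Q^2=0$.

\section{Faithful representations on the transitive locus}\label{sec:rep}

In this section $U\subset\Spec R$ has a complement of codimension at least 3, and $A$ is a Lie--Rinehart algebra whose anchor is onto over $U$. All sheaves are sheaves on $U$. Let $\fk=\ker\rho$.

A {\bf representation} is a coherent sheaf with a flat $A$-connection. By Lemma \ref{lem:flat}(ii), representations are vector bundles, subrepresentations are subbundles, and every representation has finite length. In particular $\fk$, and hence $A$, is a vector bundle. If $\fk$ acts trivially on a representation, then the latter has an $A$-invariant frame by Lemma \ref{lem:flat}(iii).

\begin{lem}\label{lem:ext}
Let $E',E''$ be representations, and let $0\to E'_F\to V\to E''_F\to0$ be an extension of $\fk_F$-modules. Then $V$ embeds in $E_F$ for some representation $E$.
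\end{lem}
\pf Put $L=\Hom(E'',E')$. The Lie algebra cohomology sheaves $\mathcal H^q(\fk,L)$ are representations on which $\fk$ acts trivially. Let $\epsilon_1,\dots,\epsilon_m$ be an invariant frame of $\mathcal H^1(\fk,L)$.

We claim that each $\epsilon=\epsilon_l$ is the class of an extension of representations. Cover $U$ by affine open sets $U_i$. Choose $c_i\in\Gamma(U_i,A^*\otimes L)$ whose restriction to $\fk$ is a cocycle representing $\epsilon$, and let $d$ be the Chevalley--Eilenberg differential of $A$. The component of $dc_i$ in $\Omega^1\otimes\fk^*\otimes L$ represents the covariant derivative of $\epsilon$, which is zero. After correcting $c_i$ by a section of $\Omega^1\otimes L$, we therefore have $dc_i\in\Omega^2\otimes L$. On overlaps,
\[
c_i-c_j=dg_{ij}+\eta_{ij},\qquad g_{ij}\in L,\quad\eta_{ij}\in\Omega^1\otimes L .
\]
Applying $d$ shows that $dc_i$, $\eta_{ij}$ and $g_{ij}+g_{jk}+g_{ki}$ take values in $L^{\fk}$. Up to signs, they form a \v Cech--de Rham 2-cocycle with values in this trivial flat bundle. By Lemma \ref{lem:flat}(iv) it is a coboundary. So we may arrange that $dc_i=0$, $c_i-c_j=dg_{ij}$ and $g_{ij}+g_{jk}+g_{ki}=0$. These data define the required extension.

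The $m$ extensions assemble into one, $0\to E'\to E_1\to(E'')^m\to0$. The class of $V$ is $\sum\lambda_l\epsilon_l$ with $\lambda_l\in F$. Hence $V$ is the pullback of $(E_1)_F$ along $(\lambda_l):E''_F\to(E''_F)^m$, and it embeds in $(E_1\oplus E'')_F$. \qed

\begin{lem}\label{lem:embed}
Let $V$ be a finite dimensional $\fk_F$-module. Suppose that each of its composition factors occurs in the generic fibre of some representation. Then $V$ embeds in the generic fibre of a representation.
\end{lem}
\pf We first show that if $E$ is a simple representation, then $E_F$ is a semisimple $\fk_F$-module. Let $\Lambda\subset\End(E_F)$ be the unital algebra generated by $\fk_F$. Its radical is
\[
J=\{u\in\Lambda:\ \tr(uv)=0\text{ for all }v\in\Lambda\}.
\]
For $a\in A_F$ we have $[a,\Lambda]\subset\Lambda$ and $\tr[a,u]=\rho(a)\tr u$. Thus $[a,J]\subset J$, and $JE_F\cap E$ is a proper subrepresentation. It is zero, so $J=0$.

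Consequently each composition factor of $V$ is a direct summand of the generic fibre of a representation. Now use induction on the length of $V$. Write $0\to V'\to V\to V''\to0$ with $V''$ simple, $V'\subset E'_F$ and $V''\oplus V'''=E''_F$. Push out along $V'\subset E'_F$ and add $V'''$. The result contains $V$ and is an extension of $E''_F$ by $E'_F$, so Lemma \ref{lem:ext} applies. \qed

\begin{pro}\label{pro:ado}
There is a representation $E$ for which $\fk\to\End(E)$ is injective.
\end{pro}
\pf Let $\g=\fk_F$, with centre $\fz$. By Ado's theorem \cite[\S7]{Bourbaki}, we can embed $\g$ in some $\gl_m(F)$ so that $\fz$ consists of nilpotent matrices. Let $G$ be the smallest algebraic subgroup of $GL_m$ whose Lie algebra $\bar\g$ contains $\g$. Then $[\bar\g,\bar\g]\subset\g$ \cite[\S7]{Borel}. Choose a Levi decomposition $G=G_u\rtimes G_{\rm red}$ \cite{Mostow}. The group $\exp\fz$ is central and unipotent, so it lies in the unipotent radical $G_u$.

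Let $V$ be a finite dimensional $G$-submodule of $F[G/G_{\rm red}]=F[G_u]$ containing algebra generators. Then $G_u$ acts faithfully on $V$, and so does $\fz$. As a $G_{\rm red}$-module, $F[G_u]$ is the symmetric algebra of $({\rm Lie}\,G_u)^*$. Since $G_u$ acts trivially on simple $G$-modules, every $G$-composition factor of $V$ occurs in a tensor power of $\bar\g^*$. Since $\g$ acts trivially on $\bar\g/\g$, every $\g$-composition factor of $V$ occurs in a tensor power of $\g^*\oplus F$. These tensor powers are generic fibres of representations.

By Lemma \ref{lem:embed}, $V\subset(E_1)_F$ for a representation $E_1$. Then $\g$ acts faithfully on the generic fibre of $E=E_1\oplus\fk$. As $\fk$ is torsion free, this suffices. \qed

\section{Extensions and algebraicity of Lie algebroids}\label{sec:ext}

We keep the notations of Section \ref{sec:rep}, and assume in addition that
\begin{equation}\label{eq:depth}
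A=\Gamma(U,A),\qquad H^1(U,A)=0 .
\end{equation}
By (U1), this holds if $A$ is free. A {\bf cocycle} on a Lie--Rinehart algebra is an $R$-linear map $\chi$ to a free module $R^r$ with
\[
\chi[a,b]=\rho(a)\chi(b)-\rho(b)\chi(a).
\]
For $\varphi\in R^r$, we write $d\varphi$ for the cocycle $a\mapsto\rho(a)\varphi$.

\subsection{An extension defined by a tensor}

Take $E$ as in Proposition \ref{pro:ado}. Let $\At(E)$ be its Atiyah algebroid, the sheaf of derivations of $E$ together with their symbols in $T$. We regard $A$ as a subsheaf of $\At(E)$, so that $A\cap\End(E)=\fk$.

The $\fk$-invariants of $\End(E)/\fk$ form a sheaf of Lie algebras, namely the normalizer of $\fk$ modulo $\fk$. By Lemma \ref{lem:flat}(iii) this sheaf is $\cO\otimes\fn$, where $\fn$ is the finite dimensional Lie algebra of $A$-invariant sections. Let $\fc$ be the centre of $\fn$, and define
\[
B=\{D\in\At(E):\ [D,\fk]\subset\fk,\ \text{ and }[D,\nu]=0\text{ in }\End(E)/\fk\text{ for all }\nu\in\fn\}.
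\]
This sheaf contains $A$. Locally a section of $B$ is $a+\xi$, where $a\in A$ and $\xi\in\End(E)$ has class in $\cO\otimes\fc$. Sending it to this class gives an exact sequence
\begin{equation}\label{eq:B}
0\longrightarrow A\longrightarrow B\xrightarrow{\ \chi\ }\cO\otimes\fc\longrightarrow0 .
\end{equation}
Since $\fc$ is abelian and consists of $A$-invariant sections, $\chi$ is a cocycle.

Choose a surjection $R^N\to\Gamma(U,E)$, and let $K$ be the kernel of $\cO^N\to E$. Then $H^1(U,K)=0$. Let $\widetilde B\subset\At(\cO^N)=T\oplus\gl_N(\cO)$ consist of the operators which preserve $K$ and induce a section of $B$. There is an exact sequence
\begin{equation}\label{eq:Bt}
0\longrightarrow\Hom(\cO^N,K)\longrightarrow\widetilde B\longrightarrow B\longrightarrow0 .
\end{equation}
From \eqref{eq:depth}, \eqref{eq:B} and \eqref{eq:Bt} we obtain
\begin{equation}\label{eq:van}
H^1(U,\widetilde B)=0 .
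\end{equation}

Let $\tilde\fk\subset\widetilde B$ be the preimage of $\fk$. It is a subbundle of $\gl_N(\cO)$. A basis $\nu_1,\dots,\nu_m$ of $\fn$ gives sections of $\gl_N(\cO)/\tilde\fk$. By (U2), the line bundles $\det K\subset\wedge^p\cO^N$ and $\det\tilde\fk\subset\wedge^q\gl_N(\cO)$ have nowhere vanishing sections $\kappa$ and $\tau$. Put
\[
s=(\kappa,\ \tau,\ \nu_1\wedge\tau,\dots,\nu_m\wedge\tau),\qquad
W=\wedge^p\kk^N\oplus\wedge^q\gl_N\oplus(\wedge^{q+1}\gl_N)^m .
\]
By (U1), $s\in W_R:=W\otimes R$. The group $H=GL_N\times\mathbb G_m\times\mathbb G_m$ acts on $W$, where the first $\mathbb G_m$ scales the first summand and the second scales the others. Let $\h$ be its Lie algebra, and consider
\[
\lambda_s:T\oplus\h_R\longrightarrow W_R,\qquad\lambda_s(X,\xi)=Xs+\xi s .
\]
The kernel $\cB_s$ of $\lambda_s$ is a Lie--Rinehart subalgebra of the semidirect product $T\ltimes\h_R$. Let $\cJ_s\subset\cB_s$ consist of the elements $(0,\xi)$ whose $\gl_N$-component $\xi_0$ satisfies $\xi_0(e)\wedge\kappa=0$ for all $e\in R^N$.

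\begin{lem}\label{lem:model}
We have $\cB_s|_U\cong\widetilde B$. The cocycle $\chi:\cB_s\to R\otimes\fc$ is onto, vanishes on $\cJ_s$, and $A\cong\ker\chi/\cJ_s$.
\end{lem}
\pf An operator $D$ preserves a subbundle if and only if it preserves the determinant line of that subbundle. If $D\tau=u\tau$, then $D(\nu\wedge\tau)=u\,\nu\wedge\tau$ if and only if $D\nu=0$ modulo $\tilde\fk$. So $D\in\At(\cO^N)$ lies in $\widetilde B$ exactly when it can be completed by two scalar components to a section of $\cB_s$. These scalars are unique because $\kappa$ and $\tau$ vanish nowhere on $U$.

This proves the first claim, and identifies $\cJ_s|_U$ with $\Hom(\cO^N,K)$. Being kernels of maps of free modules, $\cB_s$ and $\cJ_s$ equal their modules of sections over $U$. The sequences \eqref{eq:B} and \eqref{eq:Bt} remain exact on sections, since $H^1(U,A)=H^1(U,K)=0$. The other claims follow. \qed

\subsection{Algebraicity of the tensor}

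\begin{lem}\label{lem:stable}
There is an $H$-invariant subvariety $Y\subset W$, defined over $\kk$, such that $Y_F$ is the closure of the orbit of $s\in W(F)$. If $P=(P_1,\dots,P_l)$ generates the ideal of $Y$, then the map $dP_s:W_R\to R^l$ satisfies
\[
\ker dP_s=\im\lambda_s .
\]
\end{lem}
\pf The ideal $J$ of the orbit is the kernel of the map $\sigma:F[W]\to F[H]$ given by $\sigma(f)(h)=f(hs)$. Since $\widetilde B$ is transitive, $\partial_\mu s=\xi_\mu s$ for some $\xi_\mu\in\h_F$. Let $\partial_\mu$ act on the coefficients of polynomials. Then
\[
\partial_\mu\sigma(f)=\sigma(\partial_\mu f)+\xi_\mu^L\sigma(f),
\]
where $\xi^L_\mu$ is the left invariant vector field. Hence $J$ is stable under the $\partial_\mu$. Take a reduced echelon basis of the part of $J$ of bounded degree. The derivative of a basis vector lies in this part and has zero pivot coordinates, so it is zero. By Lemma \ref{lem:flat}(i), $J$ is generated by polynomials over $\kk$. They define $Y$.

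In characteristic zero an orbit is smooth and open in its closure, and its tangent space at $s$ is $\h_Fs$. Thus $\ker dP_s=W_R\cap\h_Fs$, which contains $\im\lambda_s$.

For the converse, let $\mathcal M$ be the image sheaf of $\lambda_s$ on $U$. By transitivity, $\mathcal M=\h_\cO s$. The Lie algebroid $\widetilde B$ acts on $W\otimes\cO$ by the operators $X+\xi$, and
\[
(X+\xi)(\eta s)=(X\eta+[\xi,\eta])s .
\]
So $\mathcal M$ is a subrepresentation, hence a subbundle. An element of $\ker dP_s$ lies in $\mathcal M$ at the generic point, and is therefore a section of $\mathcal M$ over $U$. Apply \eqref{eq:van} to $0\to\widetilde B\to T\oplus\h_\cO\to\mathcal M\to0$. It shows that this section lifts to $T\oplus\h_R$. \qed

The next lemma is a finite determinacy argument in the manner of Mather \cite{Mather}, carried out for maps into the singular variety $Y$.

\begin{lem}\label{lem:det}
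There are $s'\in W\otimes R^h$, a change of coordinates $\psi$ and $h\in H(R)$ with $s=h\cdot\psi(s')$.
\end{lem}
\pf We first work with formal series. The equality of Lemma \ref{lem:stable} persists under completion, by flatness. By the Artin--Rees lemma there is an integer $e$ with the following property. For each of the maps $dP_s$ and $\lambda_s$, an element of the image which vanishes to order $j\ge e$ has a preimage vanishing to order $j-e$.

Suppose that $P(s')=0$ and that $v=s'-s$ vanishes to order $j\ge2e+3$. By Taylor's formula, $dP_s(v)$ vanishes to order $2j$. Hence
\[
v=\lambda_s(X,\xi)+w,\qquad w\in\fm^{2j-e}W_R,\qquad(X,\xi)\in\fm^{j-e}(T\oplus\h_R).
\]
The operators $X$ and $\xi$ raise the order of vanishing by at least $j-e-1$. So $\Phi=\exp(\xi)\exp(X)$ satisfies
\[
\Phi s\equiv s+\lambda_s(X,\xi)\equiv s'\mod\fm^{2j-2e-2},
\]
and $2j-2e-2\ge j+1$. Since $Y$ is $H$-invariant and defined over $\kk$, the series $\Phi^{-1}s'$ again solves $P=0$. It agrees with $s$ to order $j+1$. Repeating the step, we get a product of transformations which converges $\fm$-adically. Thus $s=h\cdot\psi(s')$, with $h(0)=1$ and $\psi$ tangent to the identity.

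By (A1), we can start from an $s'$ with coefficients in $R^h$. This proves the formal case. If $s$ is convergent, then $s(x)=h\cdot s'(y)$ is a convergent system in the unknowns $(y,h)$ with a formal solution. By (A2) it has a convergent solution with the same linear part. \qed

The pair $(\psi,h)$ acts on $T\ltimes\h_R$ by a change of coordinates and a gauge transformation. It carries $\cB_{s'}$ to $\cB_s$ and $\cJ_{s'}$ to $\cJ_s$. Transporting $U$ and $\chi$ as well, we may assume from now on that $s\in W\otimes R^h$. Then $\cB_s$ and $\cJ_s$ are defined by linear equations over $R^h$. By flatness they come from modules $\cB_s^h$ and $\cJ^h_s$ over $R^h$.

\subsection{Algebraicity of the cocycle}

\begin{lem}\label{lem:cocycle}
There are a cocycle $\chi':\cB^h_s\to R^h\otimes\fc$ and $\varphi\in\fm^2\otimes\fc$ such that $\chi=\chi'+d\varphi$.
\end{lem}
\pf We treat one component of $\chi$ at a time. We may assume $\kk=\C$, since the real case follows by complexifying and taking real parts.

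The variety $Y$ is irreducible, and the points $y\in Y$ with $\dim\h y=\dim Y$ form an open orbit $H/G$. Let $U^h\subset\Spec R^h$ be its preimage under $s$. Since $\mathcal M=\h_\cO s$ is a subbundle of rank $\dim Y$, the preimage of $U^h$ in $\Spec R$ contains $U$. By flatness, the complement of $U^h$ has codimension at least 3.

The pullback of $H\to H/G$ by $s$ is a principal $G$-bundle on $U^h$, and its Atiyah algebroid is $\cB^h_s$. By (U3), it reduces to the identity component $G^\circ$. The group $G^\circ/[G^\circ,G^\circ]$ is a product of copies of $\mathbb G_m$ and $\mathbb G_a$. By (U1) and (U2), the associated bundle for this group is trivial. A trivialization gives a cocycle
\[
\vartheta:\cB^h_s\longrightarrow R^h\otimes\g/[\g,\g],\qquad\g={\rm Lie}\,G,
\]
whose restriction to the isotropy bundle is the abelianization map.

The restriction of $\chi$ to the isotropy bundle over $U$ kills commutators. It is therefore $\ell\circ\vartheta$ for a function $\ell$ with values in $(\g/[\g,\g])^*$. For any section $b$, and any section $\xi$ of the isotropy bundle, we have
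\[
\chi[b,\xi]=\rho(b)\chi(\xi),\qquad\vartheta[b,\xi]=\rho(b)\vartheta(\xi).
\]
Hence $\rho(b)\ell=0$, and $\ell$ is constant. So $\chi-\ell\circ\vartheta$ is a cocycle which vanishes on the isotropy, that is, a closed 1-form on $U$. By (U1) and the Poincar\'e lemma, it equals $d\varphi$ with $\varphi\in R$. Finally, let $\varphi_1$ be the Taylor polynomial of degree one of $\varphi$. Put $\chi'=\ell\circ\vartheta+d\varphi_1$ and replace $\varphi$ by $\varphi-\varphi_1$. \qed

\begin{lem}\label{lem:moser}
There is an automorphism of $\cB_s$, covering a change of coordinates, which preserves $\cJ_s$ and carries $\chi$ to $\chi'$.
\end{lem}
\pf We use Moser's method. Put $\chi_t=\chi'+t\,d\varphi$. Choose $e_1,\dots,e_r\in\cB_s$ which $\chi$ maps to a basis of $\fc$. Since $\chi_t\equiv\chi$ modulo $\fm$, the matrix formed by the $\chi_t(e_j)$ is invertible. So there is a unique combination $b_t$ of the $e_j$ with $\chi_t(b_t)=-\varphi$, and its coefficients lie in $\fm^2$.

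Since $b_t\in\fm^2(T\oplus\h_R)$, its flow $\Phi_t=(\psi_t,h_t)$ exists for $0\le t\le1$, both in the formal and in the convergent case. This flow fixes $s$, so it acts on $\cB_s$ and preserves $\cJ_s$. By Cartan's formula,
\[
\frac{d}{dt}\Phi_t^*\chi_t=\Phi_t^*\big(d(\chi_t(b_t))+d\varphi\big)=0 .
\]
Thus $\Phi_1^*\chi=\chi'$. \qed

By Lemmas \ref{lem:model} and \ref{lem:moser}, after a change of coordinates we have
\[
A\cong R\otimes_{R^h}\big(\ker\chi'/\cJ^h_s\big).
\]
If $A$ is free, so is $\ker\chi'/\cJ^h_s$, by faithful flatness. We have proved the following theorem.

\begin{thm}\label{thm:one}
Let $A$ be a Lie--Rinehart algebra over $R$. Suppose that its anchor is onto over an open set $U$ whose complement has codimension at least $3$, and that \eqref{eq:depth} holds. Then $A$ is algebraic. In particular, every analytic or formal Lie algebroid which is transitive outside a set of codimension at least $3$ is algebraic.
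\end{thm}

Algebraic series converge, so such a formal Lie algebroid is isomorphic to the Taylor series of an analytic one.

\section{Higher Lie algebroids}\label{sec:higher}

\subsection{Algebraicity of Lie $n$-algebroids}

\begin{thm}\label{thm:main}
Let $\cA$ be an analytic or formal Lie $n$-algebroid which is strongly transitive outside a set of codimension at least $n+2$. Then $\cA$ is weakly equivalent to an algebraic Lie $n$-algebroid. If $l_1$ vanishes at the origin, $\cA$ itself is algebraic.
\end{thm}
\pf For $n=1$ this is Theorem \ref{thm:one}. Let $n\ge2$ and $A=H^0(\cA)$. On the complement $U$ of the given set we have an exact sequence of sheaves
\[
0\longrightarrow A_{-n+1}\longrightarrow\cdots\longrightarrow A_0\longrightarrow A\longrightarrow0 .
\]
Let $K_j$ be the image of $A_{-j}$ in $A_{-j+1}$, and put $K_0=A$. By (U1), $H^i(U,A_{-j})=0$ for $1\le i\le n$. The sequences $0\to K_{j+1}\to A_{-j}\to K_j\to0$ then give injections
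\[
H^1(U,K_j)\hookrightarrow H^2(U,K_{j+1})\hookrightarrow\cdots\hookrightarrow H^{n-j}(U,A_{-n+1})=0 .
\]
Therefore the sequence stays exact on sections over $U$. It follows that $\cA$ is a free resolution of $A$, and that $A$ satisfies \eqref{eq:depth}.

By Theorem \ref{thm:one}, we may assume $A=R\otimes_{R^h}A^h$. A minimal free resolution of $A^h$ remains a minimal free resolution over $R$, so it has at most $n$ terms. By Theorem \ref{thm:LL} it is a Lie $n$-algebroid $\cA^h$, and there is a morphism $\cA\to R\otimes_{R^h}\cA^h$ inducing the identity of $A$. Both sides resolve $A$, so this is a weak equivalence. If $l_1$ vanishes at the origin, both resolutions are minimal. Then the linear part of the morphism is invertible, and so is the morphism. \qed

Together with Example \ref{ep:courant}, this gives

\begin{cor}
Let $E$ be an analytic or formal Courant algebroid which is transitive outside a set of codimension at least $4$. Then its underlying NQ manifold is weakly equivalent to an algebraic one. It is itself algebraic if the anchor vanishes at the origin.
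\end{cor}

\subsection{Optimality of the bound}

The following construction works for arbitrary functions, including smooth ones.

\begin{pro}\label{pro:koszul}
Let $I=(f_1,\dots,f_k)\subset R$ with $k\ge2$. There is a Lie $(k-1)$-algebroid with $\rho(A_0)=I\cdot T$ which is strongly transitive outside the zero set of $I$.
\end{pro}
\pf Let $C$ be the free graded commutative $R$-algebra on generators $b^{\mu j}$ of degree 1 and $\omega_i^\sigma$ of degree $|\sigma|-1$. Here $1\le\mu\le d$, $1\le i,j\le k$, and $\sigma\subset\{1,\dots,k\}$ has at least two elements. Adjoin auxiliary generators $\xi_1,\dots,\xi_k$ of degree $-1$. Summing over repeated indices, put
\[
\alpha^\mu=f_jb^{\mu j},\qquad\beta^\mu=\xi_jb^{\mu j},\qquad\omega_i=\xi_\sigma\omega^\sigma_i,\qquad\iota=f_j\frac{\partial}{\partial\xi_j},
\]
where $\xi_\sigma$ is the ordered product of the $\xi_j$, $j\in\sigma$. For $g\in R$, let $g(x-\beta)$ denote the Taylor expansion, which is a finite sum. Let $\omega_i^{(2)}$ be the part of $\omega_i$ quadratic in $\xi$, and define $\Gamma_i^j\in C^1$ by
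\begin{equation}\label{eq:Gamma}
\xi_j\Gamma^j_i=-\beta^\mu\partial_\mu f_i-\iota\omega_i^{(2)} .
\end{equation}
Define a degree 1 derivation $Q$ of $C[\xi]$, preserving $C$, by
\[
Qg=\alpha^\mu\partial_\mu g,\qquad Q\xi_i=f_i+\xi_j\Gamma_i^j,\qquad Qb^{\mu l}=\Gamma^l_jb^{\mu j},\qquad Q(\xi_i+\omega_i)=f_i(x-\beta).
\]
The terms of order 0 and 1 in $\xi$ of the last equation hold by \eqref{eq:Gamma}. Its coefficient of $\xi_\sigma$ defines $Q\omega_i^\sigma$.

We check that $Q^2=0$. The definitions give $Q\beta^\mu=\alpha^\mu$, and hence $Q\big(g(x-\beta)\big)=0$. Applying $\iota$ to \eqref{eq:Gamma} gives $f_j\Gamma_i^j=-Qf_i$. It follows that $Q\alpha^\mu=0$, so that $Q^2g=0$. It also follows that $Q^2\xi_i$ is linear in $\xi$ with no constant term. Thus the derivation $Q^2$ preserves the order in $\xi$. Now $Q^2(\xi_i+\omega_i)=0$. The linear part of this equation is $Q^2\xi_i=0$, and the remaining parts give $Q^2\omega^\sigma_i=0$. Finally $Q^2\beta^\mu=Q\alpha^\mu=0$ gives $Q^2b^{\mu j}=0$.

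So $(C,Q)$ is a Lie $(k-1)$-algebroid, and its anchor has image $I\cdot T$. The map $l_1$ comes from the term $\iota\omega_i$. Up to signs, it is the sum of $k$ copies of the Koszul differential $\wedge^kR^k\to\cdots\to\wedge^2R^k$ of $(f_1,\dots,f_k)$. The Koszul complex is exact outside the zero set of $I$, which proves the last claim. \qed

\begin{ep}\label{ep:whitney}{\rm
In the coordinates $(x,y,t,w_1,\dots,w_n)$, consider the ideal of height $n+1$
\[
I_n=(f,w_1,\dots,w_n),\qquad f=xy\,(y-x)\big(y-(3+t)x\big)\big(y-4e^tx\big).
\]
It is not algebraic, even formally. This is Whitney's example \cite{Whitney}, and we recall the reason.

The zero set consists of five smooth surfaces through a common curve. Prime ideals of $R^h$ stay prime in $R$, by (A1). So if $I_n$ were algebraic, the five surfaces and the curve would be algebraic in the new coordinates. Along the curve, the surfaces determine five lines in a rank 2 subbundle of the normal bundle. Their cross ratios would be algebraic series in one variable, so any two of them would be algebraically dependent. But two of these cross ratios are $3+t$ and $4e^t$.}
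\end{ep}

The ideal $\Ann(T/\rho(A_0))$ is unchanged by weak equivalences. It is algebraic if the Lie $n$-algebroid is, and it equals $I$ when $\rho(A_0)=I\cdot T$. Applying Proposition \ref{pro:koszul} to $I_n$, we conclude:

\begin{thm}\label{thm:sharp}
For every $n\ge1$ there is an analytic Lie $n$-algebroid which is strongly transitive outside a set of codimension $n+1$ and is not weakly equivalent to an algebraic one, even formally.
\end{thm}

\subsection{Application to singular foliations}

For an algebraic ideal, the higher generators in Proposition \ref{pro:koszul} can be traded for generators of degree one. The formulas below are modelled on Chen's iterated integrals \cite{Chen}.

\begin{pro}\label{pro:chen}
For every ideal $I\subset R^h$ there is a Lie algebroid over $R^h$ whose anchor has image $I\cdot T$.
\end{pro}
\pf The ring $R^h$ is the henselization of the local ring of $\kk^d$ at the origin. So there is a variety $M=\{P_1=\dots=P_e=0\}\subset\kk^{d+e}$, with the $dP_a$ independent at the origin and $M\to\kk^d$ \'etale there, such that $I$ is generated by the restrictions of polynomials $f_1,\dots,f_k$. Let $m$ bound the degrees of the $f_i$ and the $P_a$. We first construct a Lie algebroid on $\kk^{d+e}$. The index $\mu$ now runs from 1 to $d+e$, and repeated indices are summed.

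Let $\mathsf T$ be the free non-unital associative algebra on letters $\xi_{j\mu}$, $1\le j\le k$, modulo words of length greater than $m$. Let $\mathfrak f\subset\mathsf T$ be the Lie algebra generated by the letters, and let $C$ be the algebra of polynomial functions on $\kk^{d+e}$ with values in $\wedge^\bullet\mathfrak f^*$. Write the tautological element of $C^1\otimes\mathfrak f$ as $\Theta=\Theta_1+\dots+\Theta_m$, according to length. Put $\Theta_1=b^{\mu j}\xi_{j\mu}$ and $\alpha^\mu=f_jb^{\mu j}$.

Let $\xi_1,\dots,\xi_k$ be the basis of $\kk^k$. For a polynomial $g$, define a $C$-linear map $\pi_g:C\otimes\mathsf T\to C\otimes\kk^k$ by
\[
\pi_g(\xi_{j_1\mu_1}\cdots\xi_{j_r\mu_r})=f_{j_1}\cdots f_{j_{r-1}}\,(\partial_{\mu_1}\cdots\partial_{\mu_r}g)\;\xi_{j_r},
\]
and put $\gamma_g=\pi_g(\Theta)=\gamma_g^j\xi_j$. Define a degree 1 derivation $Q$ of $C$, together with extensions to $C\otimes\kk^k$ and $C\otimes\mathsf T$, by
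\[
Qg=\alpha^\mu\partial_\mu g,\qquad Q\xi_i=\gamma^j_{f_i}\xi_j,\qquad Q\xi_{i\mu}=\gamma^j_{f_i}\xi_{j\mu},\qquad Q\Theta=-\Theta^2 .
\]
The third formula preserves $C\otimes\mathfrak f$, and $\Theta^2=\frac12[\Theta,\Theta]$. So the last formula defines $Q$ on $\mathfrak f^*$.

A symmetric multilinear function of the letters kills Lie elements of length at least 2. This gives the first two of the following identities, for $\deg g\le m$:
\[
f_j\gamma^j_g=Qg,\qquad\pi_g(\Theta^2)=\alpha^\mu\gamma_{\partial_\mu g},\qquad Q\pi_g(u)=\pi_g(Qu)+\alpha^\mu\pi_{\partial_\mu g}(u).
\]
In the second identity only the products $\Theta_1\Theta_r$ contribute, and the truncation does no harm because $\pi_{\partial_\mu g}(\Theta_m)=0$. The third identity follows from the Leibniz rule and the first identity for $g=f_i$.

Taking $u=\Theta$, we get $Q\gamma_g=0$. With $g=f_i$, this says that $Q^2$ kills the $\xi_i$ and the $\xi_{i\mu}$. Since $Q^2\Theta=\Theta^3-\Theta^3=0$, it then kills $\mathfrak f^*$. The equation $Q\Theta_1=0$ and the first identity give $Q\alpha^\mu=0$, so $Q^2g=0$ for every polynomial $g$. Thus $(C,Q)$ is a Lie algebroid.

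By $QP_a=f_j\gamma^j_{P_a}$ and $Q\gamma_{P_a}=0$, the ideal generated by the $P_a$ and the $\gamma^j_{P_a}$ is stable under $Q$. The 1-forms $\gamma^j_{P_a}$ are independent near the origin, since their parts of length one are $b^{\mu j}\partial_\mu P_a$. Hence this ideal defines a Lie subalgebroid over $M$ near the origin.

Its anchor takes values in vector fields which are tangent to $M$ and have coefficients in $I$. As $TM$ is a direct summand of $T\kk^{d+e}|_M$, these lie in $I\cdot TM$. Conversely, if $X$ is tangent to $M$, then $X^\mu\xi_{j\mu}$ is a section of the subalgebroid with anchor $f_jX$. Extending scalars to $R^h$ completes the proof. \qed

In particular, every algebraic singularity of codimension at least 3 is the singular set of a Lie algebroid as in Theorem \ref{thm:one}. We now combine the two results.

\begin{thm}\label{thm:ideal}
Let $I=(f_1,\dots,f_k)\subset\kk\{x\}$ be an ideal of height at least $3$. The following are equivalent.
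\begin{itemize}
\item[\rm(a)] There are analytic coordinates in which $I$ is generated by algebraic series.
\item[\rm(b)] There is an analytic Lie algebroid whose anchor has image $I\cdot T$.
\item[\rm(c)] There is a formal Lie algebroid whose anchor has as image the completion of $I\cdot T$.
\end{itemize}
For $\kk=\R$, they are also equivalent to:
\begin{itemize}
\item[\rm(d)] Near the origin, the smooth singular foliation generated by the $f_i\partial_\mu$ is the image of the anchor of a smooth Lie algebroid of finite rank.
\end{itemize}
\end{thm}
\pf Proposition \ref{pro:chen} shows that (a) implies (b). Clearly (b) implies (c) and (d), and (d) implies (c) by taking Taylor series.

Assume (c). The formal Lie algebroid is transitive outside the zero set of $I$, so it is algebraic by Theorem \ref{thm:one}. Hence so is the ideal $\Ann(T/\rho(A))$, which is the completion of $I$. This means that there are a tuple $f'$ of algebraic series, formal coordinates $y(x)$, and matrices $G,G'$ of formal series with
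\[
f'(y)=G\,f(x),\qquad f(x)=G'f'(y).
\]
Subtract from $G$ and $G'$ their constant terms. We then have a convergent system to which (A2) applies. A convergent solution with the same linear part of $y$ gives (a). \qed

\begin{ep}{\rm
The ideal $I_2$ of Example \ref{ep:whitney} has height 3. So the foliation $I_2\cdot T$ on $\R^5$ is not induced by a smooth Lie algebroid on any neighbourhood of the origin, although Proposition \ref{pro:koszul} gives a Lie 2-algebroid inducing it. If $e^t$ is replaced by any of its Taylor polynomials, a Lie algebroid exists by Proposition \ref{pro:chen}. Thus no finite jet of the generators detects the obstruction.

The assumption on the height is needed. The ideal $I_1$ is not algebraic, and yet $I_1\cdot T$ comes from a Lie algebroid by Proposition \ref{pro:koszul}.}
\end{ep}

\begin{rmk}[Comparison with other works]
Laurent-Gengoux, Lavau and Strobl \cite{LLS} attach a Lie $\infty$-algebroid to every analytic singular foliation, and use its $3$-bracket to obstruct Lie algebroids of minimal rank. Theorem \ref{thm:one} constrains Lie algebroids of every rank. It applies to any foliation $\mathcal F$ for which $T/\mathcal F$ has support of codimension at least $3$: if $\mathcal F$ comes from a Lie algebroid, then it has algebraic generators in suitable coordinates. Proposition \ref{pro:chen} extends the existence result of \cite{DHKQ} from powers of the maximal ideal to all algebraic ideals.

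Codimension three enters through $H^1(U,\cO)=0$, as it does in Malgrange's singular Frobenius theorem \cite{Malgrange}. The combination of finite determinacy with approximation is familiar from the algebraization of isolated singularities \cite{Artin69,Elkik}. There the obstructions to determinacy have finite length because the singularity is a point. Here they vanish, whatever the dimension of the singular set, because the tensor $s$ comes from a Lie algebroid.
\end{rmk}

\end{document}
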